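# Approximating free groups by finite $p$-groups, and the Herwig–Lascar problem for almost all subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a finitely generated free group and $p$ a prime. We show that every finite quotient of $F$ can be simulated in a finite $p$-quotient with boundedly many errors in each ball of an arbitrarily large radius. It follows that the pro-$p$ completion of $F$ weakly contains every probability measure preserving action of $F$, which answers a question of Abért and Elek. We then show how to remove the errors using a second prime. As a result, every subgroup whose generators satisfy a $1/8$ small cancellation condition is closed in the pro-odd topology. Herwig and Lascar's question on that topology, which is equivalent to the extension problem for tournaments, therefore has a positive answer for almost all subgroups of every rank.

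## 1. Introduction

Throughout, $F$ is the free group on a finite set $A$ with $d=|A|\ge2$.

The theorems of Ash, Herwig–Lascar and Ribes–Zalesskii say that $F$ is well approximated by finite groups. Auinger, Bitterlich and Otto [ABO] prove their equivalence and strengthen them. This paper asks how much approximation remains when the finite groups must be $p$-groups, solvable groups, or groups of odd order.

### Two questions and what was known

**The Herwig–Lascar problem.** A subgroup $H\le F$ is *closed in the pro-odd topology* if it is the intersection of the subgroups $HN$, where $N$ runs over the normal subgroups of finite odd index. The prosolvable, pro-$p$ and pro-$\{p,q\}$ topologies are defined in the same way. Herwig and Lascar [HL] asked:

> If $H\le F$ is finitely generated, and $g^2\in H$ implies $g\in H$, is $H$ closed in the pro-odd topology?

They showed that a positive answer for all $H$ is equivalent to the extension property for partial automorphisms (EPPA) of finite tournaments. The problem is still open; see [EG, Ko].

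Subgroups that are already closed in a pro-$p$ or the pronilpotent topology can be recognised algorithmically [RZ, MSW]. Huang, Pawliuk, Sabok and Wise [HPSW] answered the question positively for cyclic subgroups. They also found a malnormal subgroup that is closed in no pro-$p$ topology. Etedadialiabadi and Gao [EG] recently treated certain two-generator subgroups of the form $\langle a,w^{-1}aw\rangle$.

**The Abért–Elek question.** Kechris [Ke] proved that the action of $F$ on its profinite completion $\widehat F$ weakly contains every probability measure preserving (p.m.p.) action of $F$; see also Bowen [Bo]. Lubotzky and Shalom [LS] proved that the unitary representations of $F$ with finite image weakly contain all unitary representations. Abért and Elek [AE, §9] asked whether the action on $\widehat F$ is weakly equivalent to the action on the pro-$p$ completion $\widehat F_p$.

### New results

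Let $\pi\colon F\to\Lambda$ be a homomorphism to a finite group, $\Omega$ a right $F$-set, and $c\colon\Omega\to\Lambda$ a map. The Schreier graph of $\Omega$ has an edge $(\omega,a)$ from $\omega$ to $\omega a$ for each $a\in A$. Call this edge *good* if
$$c(\omega a)=c(\omega)\pi(a),$$
and *bad* otherwise. If $F$ acts on $\Omega$ through a $p$-group and $\pi(F)$ is not a $p$-group, bad edges are unavoidable. They can nevertheless be made uniformly sparse.

**Theorem A.** *Let $p$ be a prime, $\pi\colon F\to\Lambda$ a homomorphism to a finite group, and $k=2p|\Lambda|^2$. For every $R\ge 1$ there are a finite $p$-quotient $G$ of $F$ and a map $c\colon G\to\Lambda$ such that the Cayley graph of $G$ has girth greater than $2R$ and each of its balls of radius $R$ contains at most $k$ bad edges.*

The bound $k$ does not depend on $R$. The first consequence answers the question of Abért and Elek, and strengthens the theorems of Kechris and Lubotzky–Shalom.

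**Theorem B.** *Let $p$ be a prime.*

1. *The actions of $F$ on $\widehat F_p$ and $\widehat F$ are weakly equivalent. Hence the action on $\widehat F_p$ weakly contains every p.m.p. action of $F$.*
2. *The unitary representations of $F$ that factor through finite $p$-groups weakly contain all unitary representations. That is, for every $x\in\mathbb C[F]$,*
$$\|x\|_{C^*(F)}=\sup\{\|x\|_{\ell^2(G)\to\ell^2(G)}: G\text{ a finite $p$-quotient of }F\}.$$
3. *For every $\varepsilon>0$, every finite metric space $X$ embeds isometrically in a finite metric space carrying a $p$-group of isometries such that each partial isometry of $X$ is within $\varepsilon$, on its domain, of an element of this group.*

The next result is exact. Call a tuple $w_1,\dots,w_r$ of reduced words *$s$-separated* if no word of length $s$ has two different occurrences as a subword in the list $w_1,w_1^{-1},\dots,w_r,w_r^{-1}$.

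**Theorem C.** *For any two distinct primes $p,q$ there is a constant $n(p,q)$ with the following property. Let $s\ge1$, let $w_1,\dots,w_r$ be $s$-separated, and suppose $|w_i|\ge n(p,q)\,s$ for all $i$. Then $H=\langle w_1,\dots,w_r\rangle$ is closed in the pro-$\{p,q\}$ topology of $F$.*

*Moreover, the Stallings graph of $H$ embeds in a finite $F$-set on which $F$ acts through a group having an elementary abelian normal $q$-subgroup of $p$-power index.*

*One can take $n(3,7)=8$ and $n(2,3)=6$.*

Thus overlaps shorter than $\lfloor L/8\rfloor$, where $L=\min|w_i|$, force closedness in the pro-odd topology. Overlaps shorter than $\lfloor L/6\rfloor$ force closedness in the prosolvable topology. There is no restriction on the rank $r$. Two primes are necessary, since such an $H$ can be a proper subgroup that maps onto every nilpotent quotient of $F$ (Section 7).

**Corollary D.** *Let $H$ be generated by $r=r(L)$ independent, uniformly random reduced words of length $L$, where $r\le(2d-1)^{\delta L}$ for a fixed $\delta$. If $\delta<1/16$, then $H$ is closed in the pro-odd topology with probability tending to $1$ as $L\to\infty$. If $\delta<1/12$, the same holds for the prosolvable topology. In particular, both conclusions hold for every fixed $r$.*

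By contrast, Mann [Ma] proved that sufficiently many Haar-random elements topologically generate the prosolvable completion of $F$ with positive probability. Corollary D shows that long random words almost never do.

**Corollary E.** *Let $T$ be a finite tournament with a family of partial automorphisms indexed by $A$. Suppose that the $A$-labelled graph of this family is connected, and that its fundamental group is generated by an $s$-separated tuple of words of length at least $8s$. Then these partial automorphisms extend to automorphisms of a finite tournament containing $T$.*

**Scope.** The Abért–Elek question is answered in full. The Herwig–Lascar problem is not: we solve it for the subgroups of Theorem C, which are generic by Corollary D. Section 7 shows that a positive solution for all tournaments would need groups more complicated than those constructed here.

## 2. Conventions

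Actions on sets are on the right. Traversing an edge $(\omega,a)$ backwards reads the letter $a^{-1}$. The ball $B(\omega,R)$ is the union of the paths of length at most $R$ starting at $\omega$. It is a tree if the girth exceeds $2R$.

A *$p$-cover* is a nonempty finite $F$-set on which $F$ acts through a $p$-group. A surjective map of $F$-sets is a covering of Schreier graphs. The preimage of a subtree is then a disjoint union of copies of it, called its *lifts*.

We use the standard theory of Stallings graphs [St]. For reduced words $w_1,\dots,w_r$ generating $H$, the Stallings graph of $H$ is the subgraph of the Schreier graph of $H\backslash F$ formed by the loops at $H$ labelled $w_1,\dots,w_r$. Its fundamental group is $H$. We also use that free groups are residually finite $p$-groups.

## 3. Proof of Theorem A

Fix a cyclic $p$-group $V$, written additively, with $|\Lambda|\le|V|\le p|\Lambda|$. Fix any surjection of sets $\sigma\colon V\to\Lambda$. Note that $k\ge2|\Lambda||V|$.

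The idea is to attempt different repairs at many bad edges of a tree, so that on every sheet of a cover at least one attempt succeeds.

**Lemma 1.** *Let $\Omega$ be a $p$-cover and $c\colon\Omega\to\Lambda$ a map. Let $\mathcal T$ be a family of vertex-disjoint subtrees of the Schreier graph, each containing more than $k$ bad edges. Then there are a $p$-cover $\Omega'$, a covering $\Omega'\to\Omega$ and a map $c'\colon\Omega'\to\Lambda$ such that*

1. *every lift of a good edge is good;*
2. *for each $T\in\mathcal T$, every lift of $T$ has fewer bad edges than $T$.*

*Proof.* Choose a root in each $T\in\mathcal T$. For a vertex $\omega$ of $T$, let $v_\omega\in F$ be the label of the path in $T$ from the root to $\omega$, and put
$$f(\omega)=c(\omega)\pi(v_\omega)^{-1}.$$
An edge of $T$ is good exactly when $f$ has the same value at its two ends.

Deleting the bad edges cuts $T$ into *blocks*, and $f$ is constant on each block. The blocks, joined by the bad edges, form a tree with more than $2|\Lambda||V|$ vertices. A tree is bipartite, so we can choose more than $|\Lambda||V|$ pairwise non-adjacent blocks. For each chosen block $C$, pick an adjacent block $C^*$. By the pigeonhole principle, there are $\delta\in\Lambda$ and distinct chosen blocks $C_z$, indexed by $z\in V$, with
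$$f(C_z)=\delta f(C_z^*)\qquad(z\in V).$$
Define a $V$-valued function $h$ on the vertices of $T$ by setting $h=z$ on $C_z$ and $h=0$ on all remaining blocks. In particular, $h=0$ on every $C_z^*$.

Do this for every $T\in\mathcal T$. Put $\gamma(\omega,a)=h(\omega a)-h(\omega)$ if $(\omega,a)$ is an edge of a member of $\mathcal T$, and put $\gamma(\omega,a)=0$ otherwise. Define
$$\Omega'=\Omega\times V,\qquad(\omega,u)a=(\omega a,\,u+\gamma(\omega,a)),\qquad c'(\omega,u)=\sigma(u)c(\omega).$$
The group $F$ acts on $\Omega'$ through a subgroup of the wreath product of $V$ with a $p$-group. So $\Omega'$ is a $p$-cover. Since $\gamma$ vanishes on good edges, (1) holds.

Each lift of $T$ has vertex set $\{(\omega,u+h(\omega)):\omega\in T\}$ for some $u\in V$. On this lift, the function corresponding to $f$ is
$$f'(\omega)=\sigma(u+h(\omega))f(\omega).$$
Since $\sigma$ is onto, there is $z\in V$ with $\sigma(u+z)=\sigma(u)\delta^{-1}$. Then
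$$f'(C_z)=\sigma(u+z)\,\delta f(C_z^*)=\sigma(u)f(C_z^*)=f'(C_z^*).$$
So the bad edge between $C_z$ and $C_z^*$ becomes good in this lift. Together with (1), this proves (2). ∎

*Proof of Theorem A.* Start with a finite $p$-quotient $\Omega_0$ of $F$ whose Cayley graph has girth greater than $2R$, and with any map $\Omega_0\to\Lambda$. Let $B_1,\dots,B_m$ be its balls of radius $R$. They are trees, and the balls of radius $R$ in any cover of $\Omega_0$ are exactly their lifts.

Suppose that in the current cover some lifts of $B_1$ have more than $k$ bad edges. These lifts are disjoint, so we can apply Lemma 1 to all of them at once. The largest number of bad edges in a lift of $B_1$ decreases. After finitely many applications it is at most $k$.

Now treat $B_2,\dots,B_m$ in turn. Part (1) of the lemma preserves the bounds already obtained. We end with a $p$-cover $\Omega$ of girth greater than $2R$ in which every ball of radius $R$ has at most $k$ bad edges.

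Let $G$ be the image of $F$ in $\operatorname{Sym}(\Omega)$, and pull $c$ back along an orbit map $G\to\Omega$. This map is an isomorphism on every ball of radius $R$, so $G$ has the required properties. ∎

## 4. Proof of Theorem B

Let $G$ and $c$ be as in Theorem A. Each path labelled $a^R$ has $R$ distinct edges, of which at most $k$ are bad. Averaging over its starting point shows that the proportion of bad edges among those labelled $a$ is at most $k/R$. Hence, for every $g\in F$,
$$\frac{|\{\omega\in G:c(\omega g)\ne c(\omega)\pi(g)\}|}{|G|}\le\frac{k|g|}{R}.\tag{4.1}$$

**(1)** Recall that an action on $(X,\nu)$ is *weakly contained* in an action on $(X',\nu')$ if the following holds. For all measurable $X_1,\dots,X_m\subseteq X$, all finite $S\subseteq F$ and all $\varepsilon>0$, there are measurable $X_i'\subseteq X'$ with
$$|\nu(X_ig\cap X_j)-\nu'(X_i'g\cap X_j')|<\varepsilon\qquad(g\in S,\ 1\le i,j\le m).$$

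Measurable subsets of $\widehat F$ are approximated by preimages of subsets of finite quotients. It therefore suffices to consider subsets $X_i$ of a finite quotient $\pi\colon F\twoheadrightarrow\Lambda$.

Let $R\to\infty$. By (4.1), every limit of the distributions of $c$ is invariant under $\pi(F)=\Lambda$. So these distributions converge to the uniform one. Also by (4.1), the sets
$$c^{-1}(X_i)g\cap c^{-1}(X_j)\qquad\text{and}\qquad c^{-1}(X_i\pi(g)\cap X_j)$$
differ in a proportion of $G$ that tends to zero. For large $R$ we may therefore take $X_i'$ to be the preimage of $c^{-1}(X_i)$ in $\widehat F_p$.

Thus $\widehat F$ is weakly contained in $\widehat F_p$. The converse holds because $\widehat F_p$ is a factor of $\widehat F$. The last assertion follows from Kechris's theorem quoted in Section 1.

**(2)** By the Lubotzky–Shalom theorem, it suffices to consider a representation $\rho\circ\pi$, where $\rho$ is a unitary representation of a finite group $\Lambda$ on a space $W$. Define an isometry
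$$J\colon W\to\ell^2(G;W),\qquad(Jv)(\omega)=|G|^{-1/2}\rho(c(\omega))v.$$
Let $\tau$ be the representation $(\tau(g)f)(\omega)=f(\omega g)$, which is a multiple of the regular representation of $G$. By (4.1),
$$\|\tau(g)Jv-J\rho(\pi(g))v\|^2\le\frac{4k|g|}{R}\|v\|^2.$$
Letting $R\to\infty$ shows that $\|\rho(\pi(x))\|$ is at most the supremum in the statement, for every $x\in\mathbb C[F]$.

**(3)** By Solecki's theorem [So], $X$ embeds in a finite metric space $\widetilde X$ in which every partial isometry of $X$ extends to an isometry. Let $A$ index the partial isometries of $X$, let $\Lambda=\operatorname{Isom}(\widetilde X)$, and let $\pi(a)$ extend $a$.

Give $\widetilde X^G$ the metric obtained by averaging the distances in the coordinates. The $p$-group $G$ acts isometrically by $(fg)(\omega)=f(\omega g^{-1})$. The map $x\mapsto f_x$, where $f_x(\omega)=x\,c(\omega)^{-1}$, is an isometric embedding of $X$.

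If $xa$ is defined and $(\omega,a)$ is good, then $f_{xa}(\omega a)=f_x(\omega)$. So the distance between $f_xa$ and $f_{xa}$ is at most $k\operatorname{diam}(\widetilde X)/R$. Take $R$ large. ∎

## 5. Proof of Theorem C

We construct actions of $F$ on $G\times K$, where $G$ is a finite $p$-group and $K$ is a finite field of characteristic $q$. Each edge of the Cayley graph of $G$ acts on $K$ by a translation, by multiplication by a root of unity, or trivially. We want every $w_i$ to preserve $G\times\{0\}$.

To achieve this, we arrange that each path labelled $w_i$ meets either no translation or several. Between consecutive translations it crosses an edge that no other such path with a translation uses. The multipliers on these private edges can then be chosen, independently for each path, to make its translations cancel.

### 5.1. Sums of roots of unity

Let $\mu$ be the group of $p$-th roots of unity in characteristic $q$, and let $K=\mathbb F_q(\mu)$.

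**Lemma 2.** *There is $t=t(p,q)\ge2$ with the following property. For all $m\ge t$, all signs $\epsilon_1,\dots,\epsilon_m\in\{\pm1\}$ and all $1\le j<m$, there are $z_1,\dots,z_m\in\mu$ with*
$$\sum_{i=1}^m\epsilon_iz_i=0,\qquad\sum_{i=1}^j\epsilon_iz_i\ne0.$$
*One can take $t(2,3)=2$ and $t(3,7)=3$.*

*Proof.* We first find $\kappa$ such that every signed sumset $\pm\mu\pm\dots\pm\mu$ with $\kappa$ terms contains $K^\times$.

For $(p,q)=(2,3)$ we have $\mu=K^\times$, so $\kappa=1$ works. For $(p,q)=(3,7)$ we have $\mu=\{1,2,4\}$, $\mu+\mu=\mathbb F_7^\times$ and $\mu-\mu=\mathbb F_7$, so $\kappa=2$ works.

In general, $\mu-1$ contains $0$ and generates the same additive group as $\mu-\mu$. This group is nonzero and invariant under $\mu$, so it equals $K$. The iterated sumsets of $\mu-1$ grow strictly until they equal $K$. Hence the sum of $|K|$ copies of $\mu$ is $K$, and $\kappa=2|K|$ works.

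Signed sumsets with more than $\kappa$ terms also contain $K^\times$. Indeed, since $|\mu|\ge2$, the surplus terms can be chosen one at a time so that the remaining target stays nonzero.

Put $t=\max(2,2\kappa-1)$. One of the index sets $\{1,\dots,j\}$ and $\{j+1,\dots,m\}$ has at least $\kappa$ elements. Choose the terms in the other set to have a nonzero sum, and then choose the terms in this set to cancel it. ∎

We prove Theorem C with
$$n(p,q)=2(t+1).$$
From now on, $w_1,\dots,w_r$ satisfy its hypotheses, and $M=\max_i|w_i|$.

### 5.2. A finite model

We first build the desired pattern in a finite $F$-set $Y$, with no control over the group that acts.

Start with the labelled graph whose vertices are the nonempty reduced words of length at most $s$. It has two kinds of edges:

- a *tree edge* labelled $x$ from $u$ to $ux$, whenever $x\in A^{\pm1}$ and the concatenation $ux$ is reduced of length at most $s$;
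- for each $a\in A$, a *hub* labelled $a$ from the vertex $a^{-1}$ to the vertex $a$.

Call the words of length $s$ *leaves*. At every other vertex, each letter of $A^{\pm1}$ can be read in exactly one way.

Suppose a leaf $u$ occurs in one of the words $w_i^{\pm1}$. The occurrence is unique. Let $u'$ be the part of that word following it.

- If $|u'|\ge s+1$, then $u'$ begins with $xv^{-1}$ for a letter $x$ and a leaf $v$. Add an edge labelled $x$ from $u$ to $v$, called a *bridge*. Here $v\neq u$, and the rule applied to $v$ describes the same bridge in reverse.
- If $|u'|\le s$, attach at $u$ a new path labelled $u'$.

Each leaf receives at most one new edge, and its label does not cancel the last letter of the leaf. So each $a\in A$ defines a partial permutation of the vertex set. Extend these arbitrarily to permutations. This gives $Y$.

We number the edges of a path $1,2,\dots$, and say that the path is at *time $n$* after traversing $n$ edges.

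**Lemma 3.**

1. *On a reduced path in $Y$, the positions of two hub crossings differ by at least $2s$.*
2. *If a path labelled $w_i$ crosses a hub at position $n$, then it crosses hubs exactly at the positions congruent to $n$ modulo $2s$. Between consecutive hub crossings it crosses a bridge.*
3. *If a path labelled $w_i$ crosses a hub and visits a leaf $u$, then $u$ determines both $i$ and the time of the visit.*

*Proof.* After crossing a hub, a reduced path must climb $s-1$ tree edges to a leaf, unless it ends first. Its next edge is neither a tree edge nor a hub. The same holds for the reversed path. So consecutive hub crossings at positions $n<n'$ satisfy $n+s\le n'-s$. This proves (1).

Now follow a path labelled $w_i$ forward from a hub crossing at position $n$. If it reaches a leaf, this leaf is the subword of $w_i$ in positions $n,\dots,n+s-1$. That occurrence is unique. So the path either continues along the attached path to its end, or crosses the bridge and descends to a hub, which it crosses at position $n+2s$. Repeating this argument, and applying it to $w_i^{-1}$, proves (2).

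This description also shows that each visit to a leaf $u$ comes from an occurrence of $u$ in $w_i$ or $w_i^{-1}$ that ends at that point of the path. Uniqueness of occurrences gives (3). ∎

### 5.3. Transfer to a $p$-group

Let $\pi\colon F\to\Lambda\le\operatorname{Sym}(Y)$ be the action on $Y$. Put
$$k=2p|\Lambda|^2,\qquad b=krM^2,\qquad R_0=(b+2)M,\qquad R=(k+1)(2R_0+1).$$
Take $G$ and $c\colon G\to\Lambda$ from Theorem A.

A ball of radius $R$ is a tree and contains $k+1$ disjoint balls of radius $R_0$. So we can fix $\omega_0\in G$ such that
$$B(\omega_0,R_0)\text{ contains no bad edge.}\tag{5.1}$$

For $y\in Y$, consider the map $c_y\colon G\to Y$ given by $c_y(\omega)=y\,c(\omega)$. It sends good edges to edges with the same label. Since $c(\omega_0)$ is a permutation of $Y$, we can prescribe $c_y(\omega_0)$ arbitrarily by choosing $y$. For now, fix any $y$.

- A *mark* is a good edge that $c_y$ sends to a hub.
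- A *route* is a path in the Cayley graph of $G$ labelled by one of $w_1,\dots,w_r$. Routes are simple paths, by the girth bound.
- A route is *active* if it contains a mark and no bad edge.

An active route maps to a path as in Lemma 3(2). Also, a route is determined by its label and its location at any one time. Lemma 3 therefore gives three properties.

**(P1)** Every active route contains at least $t+1$ marks.

**(P2)** A vertex that $c_y$ sends to a leaf lies on at most one active route.

**(P3)** Between any two marks of an active route there is an edge of that route lying on no other active route.

For (P1), use $|w_i|\ge2s(t+1)$. For (P3), take an edge that maps to a bridge, and apply (P2) to one of its ends.

### 5.4. Removing the errors

A route through a bad edge may contain too few marks, so we discard its marks. This can force further discards. The next lemma shows that the process stays near the bad edges. It is here that we need $k$ to be independent of $R$.

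**Lemma 4.** *There is a set $Z$ of marks such that*

1. *every route that meets $Z$ is active and contains at least $t$ edges of $Z$;*
2. *every mark in $B(\omega_0,M)$ belongs to $Z$.*

*Proof.* Let $D_0$ be the set of marks lying on a route that contains a bad edge. Obtain $D_{j+1}$ from $D_j$ by adding all marks of every active route that has at least two marks in $D_j$. Let $D=\bigcup_jD_j$, and let $Z$ be the set of marks outside $D$.

A route that meets $Z$ has no bad edge and has at most one mark in $D$. So (1) follows from (P1).

For (2), let $I$ be the bipartite incidence graph between marks and active routes.

*Claim 1: $I$ has no cycle of length at most $4b$.* Suppose $e_1,\rho_1,e_2,\rho_2,\dots,e_h,\rho_h$ is a cycle, with $2\le h\le2b$. Choose an endpoint of each mark $e_j$. Walking along $\rho_j$ from the chosen endpoint of $e_j$ to that of $e_{j+1}$, with indices modulo $h$, gives a closed walk of length at most $2bM\le R$. By (P3), it crosses some edge of $\rho_1$ exactly once. This is impossible, because the walk lies in a ball of radius $R$, which is a tree.

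Define the *level* of $e\in D$ to be the least $j$ with $e\in D_j$.

*Claim 2: no mark has level $b$.* A mark $e$ of level $j\ge1$ lies on an active route $\rho(e)$ that contains two marks of smaller level. At least one of the two has level exactly $j-1$. Call these two marks the *children* of $e$. If a child $e'$ has positive level, then $\rho(e')\ne\rho(e)$, since every mark on $\rho(e')$ has level at most that of $e'$.

Suppose $e$ has level $b$. Taking children repeatedly gives a rooted tree of depth $b$ in which each internal node has two children. It has at least $b+1$ terminal nodes, and they are marks in $D_0$. The paths from the root to these nodes give distinct non-backtracking walks in $I$ of length at most $2b$. By Claim 1, the walks have distinct endpoints.

We have thus found $b+1$ distinct marks, each lying on a route through a bad edge. All these routes lie in the ball of radius $(b+1)M\le R$ about an endpoint of $e$. That ball contains at most $k$ bad edges. Each edge lies on at most $rM$ routes, and each route has at most $M$ edges. So there are at most $krM^2=b$ such marks, a contradiction.

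By Claim 2, $D=D_{b-1}$. Every mark of $D$ is therefore joined to a bad edge by a chain of at most $b$ routes, with consecutive routes sharing an edge. If such a mark lay in $B(\omega_0,M)$, there would be a bad edge in $B(\omega_0,(b+1)M)$. This contradicts (5.1). ∎

### 5.5. The affine actions

We attach an affine permutation $\varphi_e$ of $K$ to every edge $e$. Each $a\in A$ will then act on $G\times K$ by
$$(\omega,x)a=(\omega a,\varphi_{(\omega,a)}(x)).\tag{5.2}$$

For $e\in Z$, put $\varphi_e(x)=x+1$.

Consider a route that meets $Z$. Let $e_1,\dots,e_m$ be its edges in $Z$, in order, so that $m\ge t$. Let $\epsilon_i=1$ or $-1$ according as the route traverses $e_i$ forwards or backwards. By Lemma 2, choose $z_1,\dots,z_m\in\mu$ with $\sum_i\epsilon_iz_i=0$. We may also require one specified proper partial sum to be nonzero.

For each $i<m$, pick an edge between $e_i$ and $e_{i+1}$ that maps to a bridge. Let it act, in the direction of the route, as multiplication by $z_i/z_{i+1}$. As in (P3), this edge lies on no other active route. So the choices for different routes do not interfere.

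All remaining edges act trivially.

Start at the beginning of such a route with $x=0$. By induction on $j$, the value immediately after crossing $e_j$ is
$$z_j^{-1}\sum_{i=1}^j\epsilon_iz_i.\tag{5.3}$$
Hence the value at the end of the route is $0$. Along a route that does not meet $Z$, all the maps are linear, so the value stays $0$. We conclude that
$$H\text{ preserves the set }X_0=G\times\{0\}.$$

The action (5.2) factors through a subgroup of
$$(K\rtimes\mu)\wr G=K^G\rtimes(\mu\wr G).$$
Here $K^G$ is an elementary abelian $q$-group and $\mu\wr G$ is a $p$-group.

### 5.6. Separating the vertices of the Stallings graph

**Lemma 5.** *Let $u$ be a prefix of $w_i$ and $v$ a prefix of $w_j$, with $Hu\ne Hv$. The choices above can be made so that $uv^{-1}$ does not preserve $X_0$.*

*Proof.* Call a prefix of $w_i$ *interior* if its length $n$ satisfies $s\le n\le|w_i|-s-1$.

*Case 1: one of $u,v$ is interior.* By symmetry we may assume that $u$ is. Put $n=|u|$. Choose $y$ so that $c_y(\omega_0)$ is the leaf formed by the last $s$ letters of $u$.

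Let $\rho$ be the route labelled $w_i$ that is at $\omega_0$ at time $n$. By (5.1), it has no bad edge. By the choice of $y$ and Lemma 3(2), it has consecutive marks at positions $n-s+1$ and $n+s+1$. All its marks lie in $Z$, by Lemma 4(2). Choose its multipliers so that the partial sum (5.3) at the first of these two marks is nonzero. Then
$$(\omega_0u^{-1},0)\,u=(\omega_0,x)\qquad\text{with }x\ne0.$$

Suppose $uv^{-1}$ preserves $X_0$. Then $(\omega_0v^{-1},0)\,v=(\omega_0,x)$. Since $x\neq0$, the route labelled $w_j$ starting at $\omega_0v^{-1}$ meets $Z$, so it is active. It passes through $\omega_0$ at time $|v|$. By (P2) it equals $\rho$. Hence $j=i$ and $v=u$, a contradiction.

*Case 2: neither is interior.* A non-interior prefix either has length less than $s$, or omits at most $s$ letters of its generator. So $Hu=Hu'$ and $Hv=Hv'$ for some words $u',v'$ of length at most $s$. The reduced form $g$ of $u'v'^{-1}$ satisfies $1\le|g|\le2s$ and $uv^{-1}\in HgH$.

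Choose $y$ so that the path labelled $g$ from $c_y(\omega_0)$ begins with a hub. By Lemma 3(1), this is its only hub crossing. By (5.1) and Lemma 4(2), the path labelled $g$ from $\omega_0$ contains exactly one edge of $Z$. So $(\omega_0,0)g\notin X_0$. Since $H$ preserves $X_0$, the element $uv^{-1}$ does not. ∎

*Proof of Theorem C.* For each of the finitely many pairs in Lemma 5, take the action it provides and the setwise stabiliser of $X_0$ in that action. Let $U$ be the intersection of these stabilisers. Then $H\le U$, and $U$ has finite index.

The class of finite groups with an elementary abelian normal $q$-subgroup of $p$-power index is closed under finite direct products, subgroups and quotients. So $F$ acts on $U\backslash F$ through a group in this class.

The vertices of the Stallings graph of $H$ are the cosets $Hu$, where $u$ is a prefix of a generator. By Lemma 5, the map $Hu\mapsto Uu$ is injective on them. Thus the Stallings graph embeds in the Schreier graph of $U\backslash F$. In particular, $H$ is a free factor of $U$.

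The deduction of closedness is standard (compare [RZ]). Let $g\notin H$. If $g\notin U$, the normal core of $U$ separates $g$ from $H$. If $g\in U$, take a retraction $\theta\colon U\to H$, so that $g^{-1}\theta(g)\ne1$. Choose a fully invariant subgroup $N$ of $p$-power index in $U$ that does not contain $g^{-1}\theta(g)$. Then $g\notin HN$, since $g=hn$ would give $g^{-1}\theta(g)=n^{-1}\theta(n)\in N$. The normal core of $N$ in $F$ has $p$-power index in the normal core of $U$. Its index in $F$ therefore involves only the primes $p$ and $q$.

Finally, Lemma 2 gives $n(2,3)=6$ and $n(3,7)=8$. ∎

## 6. Random subgroups and tournaments

*Proof of Corollary D.* We use the usual first-moment estimate for small cancellation. Fix two different positions for subwords of length $s$ in the list $w_1^{\pm1},\dots,w_r^{\pm1}$.

If the two subwords use overlapping parts of the same $w_i$ in opposite directions, they cannot be equal. Otherwise the overlap would be a nonempty reduced word equal to its own inverse.

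In every other case, expose the letters of $w_1,\dots,w_r$ in order. Equality forces each of $s$ letters to take a value determined by earlier letters. It therefore has probability at most $(2d-1)^{-s}$.

So the tuple fails to be $s$-separated with probability at most
$$(2rL)^2(2d-1)^{-s}.$$
This tends to $0$ when $s=\lfloor L/8\rfloor$ and $\delta<1/16$, and also when $s=\lfloor L/6\rfloor$ and $\delta<1/12$. Apply Theorem C with $(p,q)=(3,7)$ and $(2,3)$, respectively. In the second case, recall that finite $\{2,3\}$-groups are solvable. ∎

For Corollary E we need the following theorem of Ribes and Zalesskii [RZ, Theorem 5.1]. *Let $\mathcal C$ be a class of finite groups closed under subgroups, quotients and extensions. Then any finite product of finitely generated pro-$\mathcal C$ closed subgroups of $F$ is pro-$\mathcal C$ closed.* In particular, all finite products of subgroups satisfying the hypothesis of Theorem C with $(p,q)=(3,7)$ are closed in the pro-odd topology.

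*Proof of Corollary E.* We follow the argument of Herwig and Lascar. Let $H$ be the fundamental group of the labelled graph on $T$. This graph embeds in the Schreier graph of $H\backslash F$, and every reduced path between two of its vertices stays inside it. The labels act as partial automorphisms of $T$. Hence no element of $F$ sends an arc of $T$ to the reverse of an arc of $T$.

Write each vertex $x\in T$ as $Hg_x$. Two pairs $(x,y)$ and $(x',y')$ lie in the same $F$-orbit exactly when
$$g_{x'}g_{y'}^{-1}\in Hg_xg_y^{-1}H.$$
By Theorem C and the Ribes–Zalesskii theorem, $H$ and these double cosets are closed in the pro-odd topology. Only finitely many pairs are involved. So there is a normal subgroup $N$ of odd index such that $T$ embeds in $X=HN\backslash F$, and no $F$-orbit on $X^2$ contains both an arc of $T$ and the reverse of an arc of $T$.

A group of odd order cannot interchange two points. So the orbits on pairs of distinct points of $X$ come in pairs of distinct, mutually reverse orbits. Choose one orbit from each such pair, including every orbit that contains an arc of $T$. This makes $X$ an $F$-invariant tournament extending $T$, and the elements of $A$ give the required automorphisms. ∎

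## 7. Two limitations

**One prime is not enough in Theorem C.** Write $A=\{a_1,\dots,a_d\}$, with $a=a_1$ and $b=a_2$. Put
$$w_i=a_i\prod_{j=iN+1}^{(i+1)N}a^jb^ja^{-j}b^{-j}\qquad(1\le i\le d).$$
Two consecutive complete syllables, away from the ends of the words, determine their position in the list $w_1^{\pm1},\dots,w_d^{\pm1}$. So repeated subwords have length $O(N)$, while $|w_i|\ge N^2$.

For large $N$, Theorem C applies to the proper subgroup $H=\langle w_1,\dots,w_d\rangle$. However, $H$ maps onto $F/[F,F]$, and hence onto every nilpotent quotient of $F$. It is therefore dense in every pro-$p$ topology.

**Bounded Fitting length is not enough for all tournaments.** The groups acting in the embedding of Theorem C have Fitting length at most two. Suppose that a finite solvable permutation group $P$ realises every order-preserving partial bijection of distinct points $x_1,\dots,x_n$, where $n\ge2$. We show by induction that $P$ has Fitting length at least $n-1$. This is clear for $n=2$.

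For $n\ge3$, pass to the orbit of $x_1$, and then to the stabiliser of the smallest block containing all the $x_i$. Every element realising a nonempty partial bijection lies in this stabiliser. Take a maximal proper block system for its action on the block. The $x_i$ do not all lie in one block of this system. Since all increasing pairs lie in one orbit, the $x_i$ lie in distinct blocks.

We may therefore assume that $P$ is primitive and faithful. Its Fitting subgroup is then regular, so the stabiliser of $x_1$ has Fitting length one less than $P$. This stabiliser realises all order-preserving partial bijections of $x_2,\dots,x_n$, and the induction is complete.

Thus EPPA for all tournaments, if true, requires groups of unbounded Fitting length, already for transitive tournaments.
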